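\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
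\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Diam}{Diam}
\DeclareMathOperator{\Vol}{Vol}

\title{Polynomial supercritical sharpness for Voronoi percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for Voronoi percolation on $\R^d$, $d\ge3$, supercritical behaviour sets in at a length which is at most a fixed power of $1/(p-p_c)$. Beyond this length, local uniqueness fails with exponentially small probability, finite clusters have exponential tails in diameter and surface order tails in volume, and slabs percolate. This makes the theorem of Dembin and Severo quantitative and uniform down to $p_c$, and the polynomial order cannot be improved. The main tool is a gluing inequality for the annealed model, which requires neither truncation nor sprinkling.
\end{abstract}

\section{Introduction}

\textbf{Motivation.} A supercritical sharpness theorem says that for every $p>p_c$ a percolation model resembles, at large scales, the same model with $p$ close to $1$. It does not say how large these scales have to be. The prediction is that they grow like a power of $1/(p-p_c)$.

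For Bernoulli percolation on $\Z^d$, sharpness is due to Grimmett \& Marstrand \cite{GM}, and it now holds on all transitive graphs \cite{DERST}. Duminil-Copin, Kozma \& Tassion \cite{DKT} bounded the relevant length by $\exp(C(p-p_c)^{-2})$. The picture near $p_c$ has changed very recently. The inequality conjectured by Kozma \& Nitzan \cite{KN}, which implies $\theta(p_c)=0$, was proved by AI systems (see \cite{Gou}), and Wu \& Yang \cite{WY} gave another proof of continuity. Feng \cite{Feng} then proved that the critical one-arm probability of bond percolation decays polynomially. All these results concern independent variables on a fixed graph.

For Voronoi percolation, the planar near-critical regime is well understood \cite{BR,Van}. In dimensions $d\ge3$, subcritical sharpness is due to Duminil-Copin, Raoufi \& Tassion \cite{DRT} and supercritical sharpness to Dembin \& Severo \cite{DS}. The latter proof goes through a Grimmett--Marstrand argument for a truncated model, and it does not quantify how the constants depend on $p$. We know of no earlier bound on this dependence in any dimension $d\ge3$. Here we prove one of the predicted polynomial form.

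\medskip
\textbf{Main results.} Under $\P_p$, the cells of the Voronoi tessellation of a Poisson process of intensity $1$ are independently black with probability $p$ and white otherwise. Let $\cV$ be the union of the black cells and $\cC_0$ the component (cluster) of the origin in $\cV$. Let $\theta(p)$ be the probability that $\cC_0$ is unbounded. The critical point $p_c=\inf\{p:\theta(p)>0\}$ lies in $(0,1)$ \cite{BBQ}.

\begin{theorem}[Polynomial supercritical sharpness]\label{thm:main}
Let $d\ge3$. There exist $\nu,c,C\in(0,\infty)$, depending only on $d$, with the following property. Set $L_p=(p-p_c)^{-\nu}\in[1,\infty]$. For all $p\in[p_c,1]$ and $R\ge1$,
\begin{align}
\P_p[R\le\Diam(\cC_0)<\infty]&\le CR^{-c}\exp\big(-cR/L_p\big),\label{eq:diam}\\
\P_p[R\le\Vol(\cC_0)<\infty]&\le CR^{-c}\exp\big(-c(R/L_p^d)^{\frac{d-1}d}\big).\label{eq:vol}
\end{align}
Moreover, for $p>p_c$ the set $\cV$ percolates in the slab $\R^2\times[0,CL_p]^{d-2}$.
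\end{theorem}

The same length governs local uniqueness. Write $\Lambda_L=[-L,L]^d$, and let $\cU(L)$ be the event that exactly one component of $\cV\cap\Lambda_{2L}$ meets both $\Lambda_{L/2}$ and $\partial\Lambda_L$.

\begin{theorem}[Local uniqueness]\label{thm:unique}
With the same constants, for all $p>p_c$ and $L\ge1$,
\[\P_p[\cU(L)]\ge1-C\exp(-cL/L_p).\]
\end{theorem}

For fixed $p>p_c$ these statements recover Theorems 1.1 and 1.2 of \cite{DS}, which we do not use. The only near-critical input that we take from the literature is the bound
\begin{equation}\label{eq:mf}
\theta(p)\ge c(p-p_c)\qquad\text{for all }p\ge p_c,
\end{equation}
from \cite[Theorem 1]{DRT}.

\medskip
\textbf{Applications.} Any renormalization argument built on local uniqueness can now be started at a scale polynomial in $1/(p-p_c)$. Uniformity in $p$ also has the following consequences. Let $\pi_p(R)$ be the probability that $\cC_0$ contains a point at distance $R$ from the origin.

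\begin{corollary}\label{cor}
Let $d\ge3$.
\begin{enumerate}[(a)]
\item One has $\pi_{p_c}(R)\le CR^{-c}$ for $R\ge1$, and $\theta$ is H\"older continuous on $[0,1]$.
\item There is $\nu'=\nu'(d)>0$ such that \eqref{eq:diam} is false whenever $\nu<\nu'$.
\end{enumerate}
\end{corollary}

\begin{remark}
By (b), a power of $1/(p-p_c)$ is the right order for $L_p$. We do not identify the right power: the exponent $\nu$ given by the proof is very large.
\end{remark}

\textbf{Strategy of proof.} We show that if $\pi_p(N)\ge N^{-\epsilon}$, for a small $\epsilon=\epsilon(d)$, then local uniqueness holds with high probability at some scale below $N$. By \eqref{eq:mf}, this hypothesis holds for $N$ polynomial in $1/(p-p_c)$. It provides a scale $n$ around which $\pi_p$ is almost constant. A second moment argument then shows that any \emph{deterministic} path of diameter of order $n$ is very likely to be connected to a given target nearby.

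The main step transfers this property to the \emph{random} path by which a cluster enters a ball (Theorem~\ref{thm:glue}). Replacing sprinkling by a gluing inequality is the programme of \cite{KN}. The idea of bounding the probability that a cluster misses a target in terms of connection probabilities of fixed paths is due to Feng \cite{Feng}, for bond percolation on finite graphs. Applying such an inequality conditionally on the tessellation would not be enough here, because the worst path could then adapt to the tessellation. We therefore prove an annealed inequality from scratch.

We select a path by a randomized depth-first search. We then bound the entropy that the cluster of the target must pay to avoid the cluster of the source. Most of the places where the two clusters come close can be hidden from the search by changing one of its random choices, and this bounds their cost. The remaining places are few, as a local surgery in the spirit of \cite{AG} and \cite[Lemma 3.7]{DS} shows. Depth-first search was used for percolation inequalities by Gladkov \cite{Gla}. That avoiding two separate clusters costs a fixed fraction of the entropy of avoiding their union is the content of the separation inequality of \cite{WY}.

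Once the gluing estimate holds at one scale, it improves rapidly at larger scales, and local uniqueness follows.

\medskip
\textbf{Organization of the paper.} Section~\ref{sec:tess} contains the geometric estimates. The gluing inequality is proved in Section~\ref{sec:glue}. Section~\ref{sec:unique} derives local uniqueness and the main results, using an estimate on deterministic paths which is proved in Section~\ref{sec:paths}.

\medskip
\textbf{Notation.} We write $B_r(x)$ for the closed Euclidean ball, $B_r=B_r(0)$, and $Q_z=z+[-\frac12,\frac12]^d$. The event $\{X\lr Y\}$ means that some component of $\cV$ meets both $X$ and $Y$, and ``$X\lr Y$ in $D$'' refers to $\cV\cap D$. Two sites of $\Z^d$ are $*$-adjacent if they are at $\ell^\infty$ distance $1$. Unless stated otherwise, $c$ and $C$ depend only on $d$ and may change from line to line.

\section{Poisson--Voronoi tessellation}\label{sec:tess}

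A \emph{configuration} $\eta$ is a locally finite set of black and white points. Cells are closed, and we identify a point $v\in\eta$ with its cell $C(v)$. Two cells are \emph{adjacent} if they intersect, so clusters correspond to connected sets of black cells. A function is \emph{increasing} if it does not decrease when a black point is added or a white point is removed. The set $\cV$ is increasing in this sense. The FKG inequality holds for the coloured Poisson process in any region \cite[Theorem 20.4]{LP}.

A ball is \emph{empty} if its interior contains no point of $\eta$. The \emph{flower} of $v$ is the union of the empty balls $B_{|y-v|}(y)$, $y\in C(v)$. Modifying $\eta$ outside the flower changes neither $C(v)$ nor the neighbours of $v$. Set
\[\cH(U,s)=\{d(y,\eta)<s\text{ for all }y\in U\}.\]
The points within distance $s$ of $U$ determine this event, and on it they also determine $\cV\cap U$. Covering $B_r$ by balls of radius $s/3$ gives
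\begin{equation}\label{eq:empty}
\P_p[\cH(B_r,s)^c]\le C(1+r/s)^de^{-cs^d}.
\end{equation}

Our surgery takes place near a sphere $\partial B_R(z)$. Let $\cN_0$ be the set of cells meeting the sphere. It is connected, since the sphere is. Let $\cN_i$ be the set of cells within graph distance $i$ of $\cN_0$. We call $\cN_1$ the \emph{zone}. Every other cell is \emph{inner} or \emph{outer}, according to the side of the sphere on which it lies. An outer cell is adjacent neither to an inner cell nor to a cell of $\cN_0$. For $\beta\in(0,1]$ define
\[\cG(z,R)=\cH\big(\{y:0.6R\le|y-z|\le1.5R\},R/100\big)\cap\{|\cN_2|\le\beta R^d\}.\]

\begin{lemma}\label{lem:geom}
On the first event in the definition of $\cG(z,R)$:
\begin{enumerate}[(a)]
\item no empty ball with centre $y$, $|y-z|\ge0.9R$, meets $B_{R/2}(z)$;
\item the cells of $\cN_2$ lie in $\{0.9R<|y-z|<1.1R\}$.
\end{enumerate}
Hence $\cG(z,R)$ depends only on the points in $\{R/2<|y-z|<2R\}$. On this event the outer cells, the zone and their adjacencies do not depend on the points in $B_{R/2}(z)$.
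\end{lemma}
\begin{proof}
A ball violating (a) contains a ball of radius $0.2R$ centred on $\partial B_{0.7R}(z)$. For (b), convexity shows that a cell $C(v)$ meeting $\{0.7R\le|y-z|\le1.4R\}$ lies in $B_{R/100}(v)$. Apply this three times, starting from the sphere.
\end{proof}

The next lemma says that requiring $\beta$ to be small costs nothing at the exponential scale.

\begin{lemma}\label{lem:thin}
There is $c_1=c_1(d)>0$ such that for every $\beta\in(0,1]$ and all sufficiently large $R$, one has $\P_p[\cG(z,R)^c]\le e^{-c_1R^d}$.
\end{lemma}
\begin{proof}
For a finite nonempty $F\subset B_2$, let $F'\subset F$ be the set $\cN_2$ associated with the tessellation of $F$ and the unit sphere. We claim that for every $\lambda>0$ there is $\delta>0$ such that, for every $F$, the $\delta$-neighbourhood of $F'$ has volume at most $\lambda$.

If not, there are sets $F_k$ such that $F_k\to F_\infty$ and $F_k'\to F_\infty'$ in the Hausdorff metric, with $\Vol(F'_\infty)\ge\lambda$. Take $v\in F'_\infty$ off the unit sphere. There are $v_k^0,v_k^1,v_k^2\in F_k$, consecutively adjacent or equal, and $v_k^3\in C(v_k^2)\cap\partial B_1$, with $v_k^0\to v$. Along a subsequence each $v_k^i$ has a limit $v^i$, and for some $i$ we have $v=v^i\ne v^{i+1}$. The point $v_k^i$ lies on the boundary of an empty ball of radius at least $|v_k^i-v_k^{i+1}|/2$. In the limit, $v$ lies on the boundary of an open ball disjoint from $F_\infty\supset F_\infty'$. So $v$ is not a density point of $F_\infty'$. Lebesgue's theorem gives $\Vol(F_\infty')=0$, a contradiction.

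By \eqref{eq:empty}, the first event in $\cG(z,R)$ fails with probability at most $Ce^{-2c_1R^d}$ for some $c_1(d)>0$. When it holds, $\cN_2$ can be computed from the points in $B_{2R}(z)$. By the claim, these points of $\cN_2$ are covered by a union of cubes of diameter $\delta R$ from a fixed grid, of total volume at most $\lambda R^d$. The number of such unions does not depend on $R$. Each one contains more than $\beta R^d$ points with probability at most $(e\lambda/\beta)^{\beta R^d}$, which is below $e^{-2c_1R^d}$ if $\lambda$ is small enough.
\end{proof}

\section{The gluing inequality}\label{sec:glue}

Let $\zeta$ be a finite configuration outside $B_{20n}$. Under $\P_p^\zeta$, the configuration is the union of $\zeta$ and of the coloured Poisson process in $B_{20n}$. Fix a black point $s\in\zeta$ and $y\in\R^d$ with $n/2\le|y|\le n$, and set
\[A=B_n,\qquad T=B_n(y),\qquad E=\{s\lr A\}\cap\{s\nlr T\}.\]
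Let $D$ be the union of the cubes $Q_z$, $z\in\Z^d\cap B_{10n}$. Let $Z$ be the set of points connected to $T$ in $D$. Call $\gamma\subset\Z^d\cap B_{5n}$ \emph{spanning} if for each $t\in[3n,4n]$ it contains some $z$ with $\big||z|-t\big|\le\sqrt d$.

\begin{theorem}[Gluing]\label{thm:glue}
For $0<p_0<p_1<1$ there is $C_0=C_0(d,p_0,p_1)$ such that the following holds for all $p\in[p_0,p_1]$, $n\ge C_0$, $k\ge1$, $\ep\in(0,1)$ and all $\zeta,s,y$. If
\begin{equation}\label{eq:hyp}
\P_p^\zeta[|\gamma\cap Z|<k]\le\ep\quad\text{for every spanning set }\gamma,
\end{equation}
then
\[\P_p^\zeta[E]\le \frac{C_0}k+\frac{C_0}{\log(1/\ep)}.\]
\end{theorem}

In this section we write $\P=\P_p^\zeta$, and constants may depend on $p_0$ and $p_1$. For $z\in\Z^d$, the \emph{block} $\omega_z$ is the configuration in $Q_z\cap B_{20n}$. The blocks are independent, and only finitely many are nontrivial.

\subsection{Two explorations}

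\textbf{The search from $s$.} If $v$ and $w$ are adjacent, we call $(v,w)$ a \emph{port} of $v$ and give it the colour of $v$. Each cell arranges its ports in a uniformly random linear order. In the \emph{port graph}, consecutive ports of a cell are joined by an edge, and $(v,w)$ is joined to $(w,v)$ by an edge called a \emph{link}. This graph has degrees at most $3$, and its black components correspond to the clusters. Each port also ranks its incident edges uniformly at random. We call these rankings \emph{priorities}.

These choices are generated by a family $\alpha$ of independent uniform variables, independent of the blocks. There is one variable for each point of $\zeta$, and $\alpha_{z,i}$ is used by the $i$-th point of $\omega_z$ in lexicographic order. The choices of a point are a function of its variable and of the positions of its neighbours.

The \emph{search} is the depth-first search of the black ports which starts at the first port of $s$ and follows the priorities. It stops on entering a port of a cell that meets $A$. (If $s$ is the only point, we just say that the search visits $s$; in this case $E$ fails.) At any time, a visited port is either on the stack or \emph{finished}. We use two standard facts.
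\begin{enumerate}[(D1)]
\item A finished port has no unvisited black neighbour.
\item Consider the self-avoiding black paths that begin at the starting port and end at their first port of a cell meeting $A$. The search succeeds if and only if there is such a path. The final stack $\Pi$ is then the first of them, in the lexicographic order given by the priorities.
\end{enumerate}
When the search succeeds, let $\Gamma$ be the set of $z\in\Z^d\cap B_{5n}$ such that $Q_z$ meets a cell on $\Pi$. This set is spanning.

Let $X$ be the set of $z$ such that $Q_z$ meets the flower of a visited cell. Changing blocks outside $X$ affects neither the search nor $X$. Two things follow. First, the event $\{z\in X\}$ does not depend on $\omega_z$. Second, given $\cX=\sigma(\alpha,X,(\omega_z)_{z\in X})$, the blocks outside $X$ are independent with their original laws. The outcome of the search is $\cX$-measurable.

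\medskip
\textbf{The exploration from $T$.} We determine $Z$ by processing cubes of $D$, as in \cite{DRT}. At each stage we take the first unprocessed cube $Q$ which meets $T$, or which meets a black point connected to $T$ inside the processed cubes. We reveal blocks in order of increasing distance from $Q$. We stop when the next block is further from $Q$ than every point of $Q$ is from the known part of the configuration. At that moment $\cV\cap Q$ is determined.

Let $z_1,z_2,\dots$ be the indices of the revealed blocks and let $\cF_t$ be generated by the first $t$ of them. This exploration does not use $\alpha$, and the final $\sigma$-algebra $\cF_\infty$ determines $Z$. We record the following property.
\begin{equation}\label{eq:reveal}
\parbox{0.86\textwidth}{If $\omega_z$ is revealed, then some cube $Q\subset D$ meeting $Z\cup T$ contains the centre of an empty ball of radius $d(Q,Q_z)$.}
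\end{equation}

\medskip
\textbf{Junctions.} Set $C_1=9\log12-\log\min(p_0,1-p_1)$ and fix $\beta\in(0,1]$ with $C_1\beta\le 4^{-d}c_1/2$. Fix $R_0\ge100\sqrt d$ such that Lemma~\ref{lem:thin} applies for all $R\ge R_0$, and assume $n\ge4R_0$. The \emph{scales} are the numbers $R=4^jR_0\le n/4$, $j\ge0$.

Let $z\in\Z^d\cap B_{11n}$ and let $R$ be a scale for which $\cG(z,R)$ holds. The cell of $s$ is outer. Since $A$ and $T$ are connected and have diameter $2n>2R$, each of them meets $\partial B_R(z)$ as soon as it meets $B_R(z)$. The \emph{junction} event $\cJ(z,R)$ is that $\cG(z,R)$ and the following four conditions hold.
\begin{enumerate}[(J1)]
\item No chain of outer black cells joins $s$ to $T$.
\item The search, run with all cells of the zone coloured black, enters the zone. We then let $W$ be the set of ports visited before this happens.
\item There is an \emph{exit}, that is, a cell of the zone which meets $A$ or is linked to an admissible component. Here a component of the graph of outer black ports not in $W$ is \emph{admissible} if it contains a port of a cell meeting $A$, and no port of a cell meeting $T$.
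\item There is a \emph{contact}, that is, a cell of the zone which meets $T$ or is adjacent to a chain of outer black cells reaching $T$.
\end{enumerate}
These conditions involve only the tessellation outside $B_{0.9R}(z)$ and the colours and random choices of outer cells. By Lemma~\ref{lem:geom}, they do not depend on the points in $B_{R/2}(z)$. Let $\Pi^{\rm out}$ and $\Gamma^{\rm out}$ be the outcomes of the search restricted to outer black ports. Write $\P_\alpha$ for the probability over $\alpha$ alone.

\begin{lemma}\label{lem:block}
Assume that $\cG(z,R)$ holds.
\begin{enumerate}[(i)]
\item If $\omega_z$ is revealed by the exploration from $T$, then (J4) holds.
\item If (J2) fails, then the search visits only outer ports, and $z\notin X$.
\item If $E$ holds and $\Pi$ contains a port which is not outer, then (J1), (J2) and (J3) hold.
\item For every $\gamma$,
\[\P_\alpha[\text{(J1) and (J2) hold, (J3) fails, }\Gamma^{\rm out}=\gamma]\le3\,\P_\alpha[z\notin X,\ \Gamma=\gamma].\]
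\item As $\omega_z$ varies, with $\alpha$ and the other blocks fixed, $\Gamma$ takes at most $\exp(CR^{2d+1})$ values.
\end{enumerate}
\end{lemma}

\begin{lemma}[Local surgery]\label{lem:surgery}
For every scale $R$,
\[\sum_{z\in\Z^d\cap B_{11n}}\P[\cJ(z,R)]\le CR^d\,e^{C_1\beta R^d}.\]
\end{lemma}

Both lemmas are proved in Section~\ref{sec:lemmas}. We first use them to prove the theorem.

\subsection{Entropy estimate}

For bounded $f\ge0$ let $\Ent(f)=\E[f\log f]-\E[f]\log\E[f]$. Recall that $\Ent(f)=\sup\{\E[fg]:\E e^g\le1\}$. In particular $\Ent$ is homogeneous and convex, and hence subadditive. We write $\Ent_z$ for the entropy with respect to $\omega_z$ alone.

\begin{lemma}\label{lem:ent}
If $f,g$ are bounded, nonnegative, decreasing functions of one block and $\E g\le3\E f$, then $\Ent(f)\le8\Ent(f+g)$.
\end{lemma}
\begin{proof}
We may assume that $\E f=1$ and $m=\E g\in(0,3]$. Let $\phi(x)=x\log x$. By convexity and the FKG inequality,
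\[\E\phi(f+g)\ge\E\phi(f+m)+\E[\phi'(f+m)(g-m)]\ge\E\phi(f+m).\]
Thus $\Ent(f+g)\ge\E\Psi(f)$, where $\Psi(x)=(x+m)\log\frac{x+m}{1+m}-x+1$. Also $\Ent(f)=\E\Phi(f)$, where $\Phi(x)=x\log x-x+1$. Both functions and their first derivatives vanish at $1$. On $[1,\infty)$ we have $\Psi''\ge\Phi''/4$. On $[0,1]$ we have $\Psi''\ge1/4$ and $\Phi(x)\le(1-x)^2$. So $\Psi\ge\Phi/8$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}] We proceed in three steps.

\medskip
\textbf{Step 1:} \emph{Few blocks are exceptional.} For $z\in B_{11n}$, let $R(z)$ be the smallest scale $R$ such that $\cG(z,R)$ holds. If there is no such scale, or if $z\notin B_{11n}$, set $R(z)=n$. Let $\cK_z$ be the event that $\omega_z$ is revealed by the exploration from $T$, and that either $R(z)=n$ or $\cJ(z,R(z))$ holds. Neither $R(z)$ nor $\cK_z$ depends on $\omega_z$. We claim that
\begin{equation}\label{eq:few}
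\sum_z\E\big[\1_{\cK_z}R(z)^{2d+1}\big]\le C.
\end{equation}
By Lemma~\ref{lem:thin}, \eqref{eq:reveal} and \eqref{eq:empty}, the terms with $R(z)=n$ contribute at most $Cn^{3d+1}e^{-cn^d}$. If $R(z)=R$ is a scale larger than $R_0$, then $\cG(z,R/4)$ fails. This event depends only on points in $B_{R/2}(z)$, so it is independent of $\cJ(z,R)$. By Lemmas~\ref{lem:thin} and~\ref{lem:surgery}, the scale $R$ contributes at most
\[CR^{3d+1}\exp\big(C_1\beta R^d-c_1(R/4)^d\big).\]
This is summable by the choice of $\beta$. The scale $R_0$ contributes a constant, and \eqref{eq:few} follows.

Suppose that $E$ holds and $z\in\Gamma\cap Z$. Then $Q_z$ is processed, so $\omega_z$ is revealed. If $R(z)<n$, then $\Pi$ uses a cell meeting $Q_z$, and this cell is not outer. By Lemma~\ref{lem:block}(i) and (iii), $\cK_z$ holds. Markov's inequality and \eqref{eq:few} give
\begin{equation}\label{eq:touch}
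\P[E,\ |\Gamma\cap Z|\ge k]\le C/k.
\end{equation}

\medskip
\textbf{Step 2:} \emph{The exploration from $T$ has bounded entropy.} Let $E_\gamma=E\cap\{\Gamma=\gamma\}$. We claim that
\begin{equation}\label{eq:cost}
\sum_\gamma\Ent\big(\P[E_\gamma\mid\cF_\infty]\big)\le C.
\end{equation}
Suppose that the exploration has a $t$-th step, and let $z=z_t$, which is $\cF_{t-1}$-measurable. Let $h_{t,\gamma}$ be the conditional probability of $E_\gamma$ given $\cF_{t-1}$ and $\omega_z$, viewed as a function of $\omega_z$. By telescoping, the left-hand side of \eqref{eq:cost} equals $\sum_t\sum_\gamma\E[\Ent_{z_t}(h_{t,\gamma})]$, where steps that do not occur are omitted.

Consider the three events
\[\mathsf a=\{z\notin X\},\qquad\mathsf b=\{z\in X\}\cap\cK_z,\qquad\mathsf c=\{z\in X\}\setminus\cK_z.\]
They do not depend on $\omega_z$. Intersecting $E_\gamma$ with them gives a decomposition $h_{t,\gamma}=h^{\mathsf a}_{t,\gamma}+h^{\mathsf b}_{t,\gamma}+h^{\mathsf c}_{t,\gamma}$, and
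\begin{equation}\label{eq:split}
\Ent_z(h_{t,\gamma})\le\Ent_z(h^{\mathsf a}_{t,\gamma}+h^{\mathsf c}_{t,\gamma})+\Ent_z(h^{\mathsf b}_{t,\gamma}).
\end{equation}

\emph{The term $\mathsf b$.} Fix $\alpha$ and all blocks except $\omega_z$, and let $x_\gamma$ be the conditional probability of $E_\gamma$. These numbers sum to at most $1$. At most $\exp(CR(z)^{2d+1})$ of them are nonzero, by Lemma~\ref{lem:block}(v) if $R(z)<n$ and trivially otherwise. Hence
\[\sum_\gamma\Ent_z(\1_{E_\gamma})=\sum_\gamma x_\gamma\log(1/x_\gamma)\le CR(z)^{2d+1}.\]
Each block is revealed at most once. By convexity and \eqref{eq:few},
\begin{equation}\label{eq:b}
\sum_t\sum_\gamma\E[\Ent_{z_t}(h^{\mathsf b}_{t,\gamma})]\le C.
\end{equation}

\emph{The term $\mathsf a$.} Let $\cX_t=\cX\vee\cF_t$. On $\{z_t\notin X\}$, the block $\omega_{z_t}$ has its original law given $\cX_{t-1}$. On this event, let $H_t$ be $\P[E\mid\cX_t]$ viewed as a function of $\omega_{z_t}$. Since $\Gamma$ is $\cX$-measurable, $h^{\mathsf a}_{t,\gamma}$ is the conditional expectation of the random function $\1_{\{z_t\notin X,\,\Gamma=\gamma\}}H_t$ given $\cF_{t-1}$. Convexity, followed by telescoping along $(\cX_t)$, gives
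\begin{equation}\label{eq:a}
\sum_t\sum_\gamma\E[\Ent_{z_t}(h^{\mathsf a}_{t,\gamma})]\le\sum_t\E\big[\1_{\{z_t\notin X\}}\Ent_{z_t}(H_t)\big]\le\Ent(\1_E)\le1.
\end{equation}

\emph{The term $\mathsf c$.} Let $V=\{s\nlr T\}$, a decreasing event which does not depend on $\alpha$. On $\mathsf c$ we have $R(z)<n$, and we work at this scale. Conditions (J2) and (J4) hold by Lemma~\ref{lem:block}(i) and (ii). If (J1) fails, then $E$ fails for every value of $\omega_z$. If (J1) holds, then (J3) fails, because $\cK_z$ does. In that case Lemma~\ref{lem:block}(iii) and (D2) show that, for every value of $\omega_z$, the event $E_\gamma$ holds if and only if $V$ holds and $\Gamma^{\rm out}=\gamma$.

Define
\[q^{\mathsf a}=\P_\alpha[z\notin X,\ \Gamma=\gamma],\qquad q^{\mathsf c}=\P_\alpha[\mathsf c,\ \text{(J1)},\ \Gamma^{\rm out}=\gamma].\]
These are functions of the blocks other than $\omega_z$, and $q^{\mathsf c}\le3q^{\mathsf a}$ by Lemma~\ref{lem:block}(iv). The functions $h^{\mathsf a}_{t,\gamma}$ and $h^{\mathsf c}_{t,\gamma}$ are obtained from $q^{\mathsf a}\1_V$ and $q^{\mathsf c}\1_V$ by integrating over the unrevealed blocks other than $\omega_z$. Therefore $f=h^{\mathsf a}_{t,\gamma}+h^{\mathsf c}_{t,\gamma}$ and $g=3h^{\mathsf a}_{t,\gamma}-h^{\mathsf c}_{t,\gamma}$ are nonnegative and decreasing, with $g\le3f$. By Lemma~\ref{lem:ent},
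\[\Ent_z(h^{\mathsf a}_{t,\gamma}+h^{\mathsf c}_{t,\gamma})\le8\Ent_z(4h^{\mathsf a}_{t,\gamma})=32\Ent_z(h^{\mathsf a}_{t,\gamma}).\]
Together with \eqref{eq:split}, \eqref{eq:b} and \eqref{eq:a}, this proves \eqref{eq:cost}.

\medskip
\textbf{Step 3:} \emph{Conclusion.} Let $\gamma$ be spanning. The event $M_\gamma=\{|\gamma\cap Z|<k\}$ belongs to $\cF_\infty$. With $\lambda=\log(1/\ep)$, assumption \eqref{eq:hyp} gives $\E[\exp(\lambda\1_{M_\gamma})]\le2$. The variational formula for the entropy yields
\[\lambda\,\P[E_\gamma\cap M_\gamma]\le\Ent\big(\P[E_\gamma\mid\cF_\infty]\big)+\P[E_\gamma]\log2.\]
Summing over $\gamma$ and using \eqref{eq:cost}, we get $\P[E,\ |\Gamma\cap Z|<k]\le C/\lambda$. Adding \eqref{eq:touch} finishes the proof.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:block} and \ref{lem:surgery}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
(i) The empty ball in \eqref{eq:reveal} meets $B_{R/2}(z)$. By Lemma~\ref{lem:geom}(a), its centre lies in $B_{0.9R}(z)$, so $Q\subset B_R(z)$. If $T$ meets $B_R(z)$, then it meets a cell of $\cN_0$. Otherwise a chain of black cells leads from $T$ to $B_R(z)$, and its first cell which is not outer is a contact.

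(ii) The true search agrees with the search in (J2) until the latter enters the zone. If that never happens, only outer cells are visited. Their flowers avoid $Q_z$ by Lemma~\ref{lem:geom}(a).

(iii) Condition (J1) follows from $s\nlr T$, and (J2) follows from (ii). Consider the last port of $\Pi$ which is not outer. If it is the end of $\Pi$, then $A$ meets the zone or an inner cell, and in both cases some cell of the zone meets $A$. Otherwise it is a port of the zone, and the rest of $\Pi$ consists of outer ports visited after all those of $W$. The component containing them reaches $A$. It does not reach $T$, since it is connected to $s$. So it is admissible, and there is an exit.

(iv) Fix the linear orders, and hence the port graph. Assume that (J1) and (J2) hold, that (J3) fails, and that $\Pi^{\rm out}=(x_0,\dots,x_m)$ exists. Let $K_j$ be the component of $x_j$ in the graph of outer black ports with $x_0,\dots,x_{j-1}$ removed.

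The outer search agrees with the search in (J2) until the latter enters the zone. Let $x_i$ be the last port of $\Pi^{\rm out}$ visited by then. We have $i<m$. The port from which the zone is entered belongs to $K_i$, so $K_i$ is linked to the zone.

Just before the outer search moves to $x_{i+1}$, every visited port other than $x_0,\dots,x_i$ is finished. By (D1), $K_{i+1}$ is therefore disjoint from $W$. It contains $x_m$, and by (J1) it lies in an admissible component. As there is no exit, $K_{i+1}$ is not linked to the zone. Hence
\[i=\max\{j:K_j\text{ is linked to the zone}\},\]
so that $i$ is determined by $\Pi^{\rm out}$.

Now move the edge $x_ix_{i+1}$ to the top of the priorities of $x_i$. The search runs as before until it enters $x_i$. It then moves to $x_{i+1}$ and remains in $K_{i+1}$. So it visits only outer ports, and $z\notin X$. By (D2), it returns the same path $\Pi^{\rm out}$. Since $i$ can be recovered from this path, our map on priorities is at most three-to-one. Priorities are uniformly distributed, and (iv) follows.

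(v) We claim that the ordered list of directed links by which $\Pi$ passes between outer cells and the zone determines the outer part of $\Pi$. Indeed, suppose that two values of $\omega_z$ give paths $\Pi_1,\Pi_2$ with the same list but different outer parts. The outer parts first diverge at an outer port, whose priorities are the same in both cases. Say the edge used by $\Pi_2$ has the higher priority. Replacing the outer segments of $\Pi_1$ by those of $\Pi_2$ gives a path which is allowed in (D2) for the first value of $\omega_z$ and precedes $\Pi_1$. This is a contradiction.

There are at most $|\cN_2|^2\le R^{2d}$ links between outer cells and the zone, so the number of lists is at most $\exp(CR^{2d}\log R)$. Finally, $\Gamma$ is determined by the outer part of $\Pi$ and by $\Gamma\cap B_{2R}(z)$. The latter has at most $2^{CR^d}$ possible values.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:surgery}]
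We first define a marker. Suppose that the search succeeds, with $\Pi=(x_0,\dots,x_m)$. Consider the indices $j$ such that the component of $x_j$, in the black port graph with $x_0,\dots,x_{j-1}$ removed, contains a port of a cell meeting $T$. If there is such an index, let $v^*$ be the point that owns $x_j$ for the largest one. Otherwise $v^*$ is undefined. We will show that
\begin{equation}\label{eq:marker}
\P[v^*\in B_{2R}(z)]\ge e^{-C_1\beta R^d}\,\P[\cJ(z,R)].
\end{equation}
Summing over $z$ then proves the lemma.

Condition on the positions of all points, and on the colours and random choices of the outer cells. This determines $\cJ(z,R)$, which we assume to hold. We now prescribe the colours in the zone and some of the random choices made there.

\medskip
\textbf{Step 1:} \emph{Choosing a chain.} Let $a$ be the cell at which the search in (J2) enters the zone. Let $e$ be an exit and $b$ a contact. The adjacency graph induced on $\cN_0\cup\{a,e,b\}$ is connected. Let $K$ be the union of two geodesics of this graph, one from $a$ to $e$ and one from $a$ to $b$. A vertex has at most three neighbours on a geodesic, so each cell of $K$ has at most six neighbours in $K$.

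Consider the self-avoiding chains in $K$ from $a$ to an exit in which no cell, except possibly the last, meets $A$. There is at least one. Let $\kappa$ be one that minimizes the distance to $b$ in $K$, and let $\kappa'$ be a geodesic of $K$ from $\kappa$ to $b$. Then
\begin{equation}\label{eq:chain}
\text{the last cell of $\kappa$ meets $A$, or $\kappa'\setminus\kappa$ contains no exit.}
\end{equation}
Otherwise we could follow $\kappa$ to the start of $\kappa'$, and then follow $\kappa'$ to its first exit outside $\kappa$. This would give a chain closer to $b$.

\medskip
\textbf{Step 2:} \emph{Steering the search.} We require $\kappa\cup\kappa'$ to be black and the rest of the zone to be white. For $v\in\kappa$, call a port of $v$ \emph{relevant} if $v\in\{a,e,b\}$ or if the port points to a cell of $K$. All neighbours of a cell of $\cN_0$ lie in the zone, so the other ports of $v$ point to white cells. Let $m_v$ be the number of relevant ports of $v$. Then $\sum_{v\in\kappa}m_v\le6|\cN_1|+3|\cN_2|\le9\beta R^d$.

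Each $v\in\kappa$ that does not meet $A$ has an \emph{arrival} port and a different \emph{departure} port, both relevant. The arrival port points to the previous cell of $\kappa$; for $v=a$, it is the port entered in (J2). The departure port points to the next cell of $\kappa$; for the last cell, it is a port linked to some admissible component $\cE$. For each such $v$ we require the following.
\begin{itemize}
\item In the linear order of $v$, the arrival port is the first relevant port and the departure port is the last.
\item At the departure port, the link has top priority. At every other relevant port, the edge to the next port in the linear order has top priority.
\end{itemize}
These requirements have probability at least $m_v^{-2}3^{-m_v}\ge12^{-m_v}$. Including the colours, the whole prescription has conditional probability at least $e^{-C_1\beta R^d}$.

\medskip
\textbf{Step 3:} \emph{Locating the marker.} Assume that the prescription holds. The search visits $W$, enters $a$ and runs along $\kappa$. In doing so it puts on the stack all relevant ports of the cells of $\kappa$ that do not meet $A$. If the last cell of $\kappa$ meets $A$, the search stops there.

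Otherwise it enters $\cE$. We claim that every black port outside $\cE$ with a neighbour in $\cE$ is then on the stack. Such a port either belongs to $W$ or is a port of the zone. In the first case it is not finished, by (D1). In the second case its cell is a black exit, which belongs to $\kappa$ by \eqref{eq:chain}, and the port is relevant. This proves the claim. So the search ends inside $\cE$. Since $\cE$ does not reach $T$, no port of $\Pi\cap\cE$ satisfies the condition in the definition of $v^*$.

In both cases, the port by which $a$ is entered does satisfy that condition. Indeed, it is joined to $b$ through $\kappa\cup\kappa'$. The cell $b$ either meets $T$ or is adjacent to an outer black chain reaching $T$, and this chain avoids $W$ by (J1). Hence $v^*$ is defined and belongs to $\kappa$. In particular $v^*\in B_{2R}(z)$, which proves \eqref{eq:marker}.
\end{proof}

\section{Local uniqueness}\label{sec:unique}

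For $\ell\ge1$ let $\ell'=\ell/(10\sqrt d)$. We call the points $x\in\ell'\Z^d$ \emph{sites}, and the \emph{box} of $x$ is $x+\Lambda_{\ell'/2}$. The \emph{boxes around $x$} are the $3^d$ boxes that meet the box of $x$. They lie in $B_\ell(x)$. A site $x$ is \emph{$\ell$-good} if $\cH(B_{4\ell}(x),\ell)$ holds and
\begin{itemize}
\item[(E)] each box around $x$ is connected to $\partial B_{3\ell}(x)$;
\item[(U)] any two black paths in $B_{2\ell}(x)$ from $B_\ell(x)$ to $\partial B_{2\ell}(x)$ are connected in $B_{4\ell}(x)$.
\end{itemize}
This event depends only on the points in $B_{5\ell}(x)$. Our goal is the following criterion.

\begin{proposition}\label{prop:crit}
There is $\epsilon=\epsilon(d)>0$ with the following property. For every $\delta>0$ there is $N_0$ such that, if $p\ge p_c$, $N\ge N_0$ and $\pi_p(N)\ge N^{-\epsilon}$, then $\P_p[0\text{ is $\ell$-good}]\ge1-\delta$ for some $\ell\in[1,N]$.
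\end{proposition}

In the notation of Section~\ref{sec:glue}, define
\[g_p(n)=\sup_{\zeta,s,y}\P_p^\zeta[s\lr B_n,\ s\nlr B_n(y)].\]
Say that $n$ is \emph{$a$-regular} for $p$ if
\begin{equation}\label{eq:reg}
\pi_p(5n)\ge(5n)^{-a}\qquad\text{and}\qquad\pi_p(t)\le(5n/t)^a\,\pi_p(5n)\quad\text{for all }1\le t\le5n.
\end{equation}
The next statement is proved in Section~\ref{sec:paths}.

\begin{proposition}\label{prop:paths}
For all $k\ge1$ and $\ep>0$ there are $a\in(0,\frac14]$ and $n_0$ such that, if $n\ge n_0$ is $a$-regular for $p$, then \eqref{eq:hyp} holds for all $\zeta$ and $y$.
\end{proposition}

Combined with Theorem~\ref{thm:glue}, it shows that $g_p$ is small at regular scales. To pass to larger scales, we make independent attempts in concentric shells. Let $\rho\ge100n$. Let $\eta^\rho$ be obtained from $\eta$ by colouring all points of $B_{\rho-30n}$ white, and set $\cH_\rho=\cH(\partial B_\rho\cup\partial B_{\rho-40n},n)$.

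\begin{lemma}\label{lem:shell}
Let $\eta$ be a finite random configuration. Assume that its restriction to the shell $\{\rho-50n<|v|<\rho+50n\}$ is Poisson and independent of the rest. Let $s$ be a black point beyond the shell, and let $x\in\partial B_\rho$.
\begin{enumerate}[(a)]
\item The points with $|v|>\rho-50n$ determine $\cH_\rho$, and on $\cH_\rho$ they determine the black set of $\eta^\rho$. On $\cH_\rho$, if $s\lr B_\rho$ in $\eta$, then $s\lr\partial B_\rho$ in $\eta^\rho$.
\item Conditionally on the points outside the shell, the probability that $s\lr\partial B_\rho$ and $s\nlr B_n(x)$ in $\eta^\rho$ is at most $C(\rho/n)^{d-1}g_p(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) On $\cH_\rho$, the black cells of $\eta^\rho$ do not meet $\partial B_{\rho-40n}$, so they lie outside this sphere. An empty ball centred outside this sphere cannot meet $B_{\rho-50n}$. This gives the first assertion. Also, the cell of a point of $B_{\rho-30n}$ does not meet $\partial B_\rho$. So a black chain from $s$, stopped at its first cell meeting $B_\rho$, remains black in $\eta^\rho$.

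(b) Take a maximal $n/2$-separated subset of $\partial B_\rho$ containing $x$, and join its points when they are at distance at most $n$. This graph is connected and has at most $C(\rho/n)^{d-1}$ edges. On the event in question there is an edge $x'x''$ with $s\lr B_n(x')$ and $s\nlr B_n(x'')$ in $\eta^\rho$. Given everything outside $B_{20n}(x')$, this has probability at most $g_p(n)$.
\end{proof}

\begin{lemma}\label{lem:boot}
Let $K=1000$. There are $\delta_0>0$ and $n_1$, depending only on $d$, such that if $n\ge n_1$ and $g_p(n)\le\delta_0/e$, then $g_p(K^jn)\le\delta_0\exp(-2^j)$ for all $j\ge0$.
\end{lemma}
\begin{proof}
Consider the event $E$ at scale $Kn$, with $Kn/2\le|y|\le Kn$. For $i=1,2,3$ let $\rho_i=Kn+100in$ and $x_i=\rho_iy/|y|$, so that $B_n(x_i)\subset B_{Kn}(y)$. Let $F_i$ be the event that $\cH_{\rho_i}$ holds and that $s\lr\partial B_{\rho_i}$ and $s\nlr B_n(x_i)$ in $\eta^{\rho_i}$.

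By Lemma~\ref{lem:shell}(a), $E\cap\bigcap_i\cH_{\rho_i}\subset\bigcap_iF_i$, and $F_i$ is determined by the $i$-th shell and what lies beyond it. Reveal the shells from the outside in, and use Lemma~\ref{lem:shell}(b) and \eqref{eq:empty}. We get
\[g_p(Kn)\le(Cg_p(n))^3+Ce^{-cn^d}.\]
The claim follows by induction on $j$, provided that $\delta_0\le1$ satisfies $C^3\delta_0^2\le1/2$ and that $n_1$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
Let $\kappa=1/(10d+10)$. Throughout, $N$ is large, uniformly in $p$.

\medskip
\textbf{Step 1:} \emph{An initial scale.} We find $n$ with $5n\in[N^{\kappa/2},N^\kappa]$ and $g_p(n)\le\delta_0/e$.

If $\cH(B_{2n},n)$ holds and all points in $B_{20n}$ are black, then $B_{2n}$ is black and $E$ fails. So there are $n_2\ge n_1$ and $p_1\in(p_c,1)$ such that $g_p(n_2)\le\delta_0/e$ for all $p\ge p_1$. For such $p$, Lemma~\ref{lem:boot} allows us to take $n=K^jn_2$ for a suitable $j$.

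Now let $p\in[p_c,p_1]$. By Theorem~\ref{thm:glue} and Proposition~\ref{prop:paths}, there is $a=a(d)\in(0,\frac14]$ such that $g_p(n)\le\delta_0/e$ for every large $a$-regular $n$. Set $\epsilon=a\kappa/2$. The function $t\mapsto t^a\pi_p(t)$ is upper semicontinuous. Let $5n$ maximize it on $[1,N^\kappa]$. Then
\[(5n)^a\ge(5n)^a\pi_p(5n)\ge N^{a\kappa}\pi_p(N)\ge N^{a\kappa/2}\ge1.\]
Hence $5n\ge N^{\kappa/2}$ and $n$ is $a$-regular, as required.

Choose $r=K^jn\in[n^2,Kn^2)$ and set $\ell=r^{4d+2}$. Then $\ell\le N$. By Lemma~\ref{lem:boot} and the hypothesis on $\pi_p(N)$,
\begin{equation}\label{eq:r}
g_p(r)\le\exp(-r^{1/30})\qquad\text{and}\qquad\pi_p(100r)\ge1/r.
\end{equation}

Let $\eta'$ consist of the Poisson points in $B_{5\ell}$, with those outside $B_{3.5\ell}$ coloured white. The event $\cH(B_{4\ell},r)$ has probability tending to $1$ as $N\to\infty$. On it, the black cells of $\eta'$ are black cells of the original configuration, have radius at most $r$, and lie in $B_{4\ell}$. Moreover, they cover $\cV\cap B_{3.4\ell}$. We may therefore check (E) and (U) in $\eta'$.

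\medskip
\textbf{Step 2:} \emph{Existence.} The ball $B_\ell$ contains $c(\ell/r)^d$ disjoint balls of radius $200r$. By \eqref{eq:r}, \eqref{eq:empty} and independence, with probability tending to $1$ one of them contains a black path of diameter at least $100r$.

Take a maximal $r/2$-separated subset of $B_{3.1\ell}$, and join its points when they are at distance at most $r$. Condition on the outside of $B_{20r}(x)$ and take a union bound. With probability at least $1-C\ell^{2d}g_p(r)$, for every edge $xx'$ and every black point $s$ of $\eta'$ outside $B_{20r}(x)$,
\[s\lr B_r(x)\quad\Longrightarrow\quad s\lr B_r(x')\qquad\text{in }\eta'.\]
For every $x$, a cluster of diameter at least $100r$ contains a point of $\eta'$ outside $B_{20r}(x)$. So the cluster found above meets all the balls $B_r(x)$. This implies (E).

\medskip
\textbf{Step 3:} \emph{Merging two clusters in a ball.} Let $\zeta$ be a finite configuration outside $B_{20r}$, and let $s_1,s_2\in\zeta$ be black. We claim that
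\begin{equation}\label{eq:merge}
\P_p^\zeta[s_1\lr B_r,\ s_2\lr B_r,\ s_1\nlr s_2]\le1-cr^{-4d}.
\end{equation}
We may assume that both events $\{s_i\lr B_r\}$ have probability at least $1/2$. Then there are $x_1,x_2\in B_r$ with $\P_p^\zeta[s_i\lr B_1(x_i)]\ge cr^{-d}$. Choose $w$ at distance $2r$ from both $x_1$ and $x_2$.

As in \cite{Cerf}, we use symmetry to connect prescribed points. Cover $\partial B_{2r}(x_i)$ by $Cr^{d-1}$ unit balls centred on it. Rotation invariance and \eqref{eq:r} give
\[\P_p[x_i\lr B_1(w)\text{ in }B_{2r}(x_i)]\ge cr^{-d}.\]
By \eqref{eq:empty}, the same bound holds under $\P_p^\zeta$. Each of the balls $B_1(x_1)$, $B_1(x_2)$, $B_1(w)$ is entirely black with probability at least $c$, since $p\ge p_c$. These seven increasing events together imply $s_1\lr s_2$. The FKG inequality gives \eqref{eq:merge}.

\medskip
\textbf{Step 4:} \emph{Uniqueness.} If (U) fails, there are black points $s_1,s_2$ of $\eta'$ outside $B_{1.9\ell}$ which are both connected to $B_\ell$ but not to each other. Condition on the points outside $B_{1.9\ell}$, and fix such a pair of black points. The expected number of pairs is at most $C\ell^{2d}$.

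We use the shells of Lemma~\ref{lem:shell}, with $r$ in place of $n$ and radii $\rho_i=\ell+100ir$, $1\le i\le\ell/(200r)$. Fix $x_i\in\partial B_{\rho_i}$. By that lemma, outside an event of probability $C\ell^dg_p(r)$ the following holds for every $i$. If $\cH_{\rho_i}$ occurs and $s_1,s_2$ are connected to $B_\ell$ in $\eta'$, then both are connected to $B_r(x_i)$ in $(\eta')^{\rho_i}$.

Let $F_i$ be the event that $\cH_{\rho_i}$ occurs and that, in $(\eta')^{\rho_i}$, the points $s_1,s_2$ are connected to $B_r(x_i)$ but not to each other. It is determined by the $i$-th shell and what lies beyond it. By \eqref{eq:merge}, its conditional probability given what lies beyond the shell is at most $1-cr^{-4d}$. Altogether,
\[\P_p[\cH(B_{4\ell},r),\ \text{(U) fails}]\le C\ell^{2d}\Big(\ell^dg_p(r)+(1-cr^{-4d})^{\lfloor\ell/(200r)\rfloor}\Big).\]
Since $\ell=r^{4d+2}$, this tends to $0$ by \eqref{eq:r}.
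\end{proof}

It remains to run a static renormalization, as in \cite[Section 4]{DS}, keeping track of $\ell$. The goodness of sites has a range of dependence which, in units of $\ell'$, depends only on $d$. So there is $\delta_1=\delta_1(d)>0$ with the following property. If $\P_p[0\text{ is $\ell$-good}]\ge1-\delta_1$, then for every site $x$ and every $k\ge1$,
\begin{equation}\label{eq:peierls}
\P_p[x\text{ belongs to a $*$-connected set of $k$ bad sites}]\le100^{-k}.
\end{equation}

\begin{lemma}\label{lem:static}
Let $p\in[0,1]$ and $\ell\ge1$ satisfy $\P_p[0\text{ is $\ell$-good}]\ge1-\delta_1$. Then $\cV$ percolates in $\R^2\times[-4\ell,4\ell]^{d-2}$. Moreover, for all $R,L\ge1$,
\begin{gather*}
\P_p[R\le\Diam(\cC_0)<\infty]\le Ce^{-cR/\ell},\qquad\P_p[\cU(L)^c]\le Ce^{-cL/\ell},\\
\P_p[R\le\Vol(\cC_0)<\infty]\le C\exp\big(-c(R/\ell^d)^{\frac{d-1}d}\big).
\end{gather*}
\end{lemma}
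\begin{proof}
If $x$ and $x'$ are adjacent good sites, the paths given by (E) for $x$ and for $x'$ are connected to each other, by (U). Planar duality and \eqref{eq:peierls} then give percolation in the slab. They also show that a cluster crossing from $\Lambda_{L/2}$ to $\partial\Lambda_L$ exists with probability at least $1-Ce^{-cL/\ell}$.

The conditions (E) and (U) also imply the following property.
\begin{itemize}
\item[(P)] Let $x$ be good, and let $U\supset B_{4\ell}(x)$ be convex. At most one component of $\cV\cap U$ of diameter larger than $4\ell$ meets a box around $x$, and such a component meets all the boxes around $x$.
\end{itemize}

Suppose that $\cC_0$ is bounded and has diameter larger than $4\ell$. Let $\mathbf C$ be the set of sites whose boxes meet $\cC_0$. Let $\Delta$ be the set of sites of $\mathbf C$ that are adjacent to the infinite component of its complement. The set $\Delta$ is $*$-connected \cite[Lemma 2.1]{DP}, and it consists of bad sites by (P). It lies within $\ell^\infty$ distance $|\Delta|\ell'$ of the origin. So \eqref{eq:peierls} bounds the probability that $|\Delta|\ge k$ by $Ce^{-k}$. On the other hand $|\Delta|\ge c\Diam(\cC_0)/\ell$, and $|\Delta|\ge c(\Vol(\cC_0)/\ell^d)^{(d-1)/d}$ by the isoperimetric inequality. This gives the two tail bounds, which are trivial for $R\le C\ell$ and $R\le C\ell^d$ respectively. (Unbounded clusters have infinite volume almost surely. To see this, let every Poisson point in a cluster of finite volume spread unit mass uniformly over the cluster, and apply mass transport.)

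Finally, let $L\ge C\ell$, and suppose that two components $\cC_1,\cC_2$ of $\cV\cap\Lambda_{2L}$ meet both $\Lambda_{L/2}$ and $\partial\Lambda_L$. Consider the annulus of sites $x$ with $0.6L\le\|x\|_\infty\le0.9L$. Let $U_1$ be the set of its sites whose box meets $\cC_1$. Let $U_2$ be the set of its sites whose box meets $\cC_2$ or misses $\cC_1$. These two sets cover the annulus, and each contains a crossing of it.

In this situation there is a $*$-path crossing the annulus all of whose sites are within lattice $\ell^\infty$ distance $1$ of both $U_1$ and $U_2$; see \cite[Lemma 2.1]{DGRST} or \cite[Lemma 4.3]{DS}. By (P), all sites of this path are bad. By \eqref{eq:peierls}, such a path exists with probability at most $C(L/\ell)^de^{-cL/\ell}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:unique}]
Apply Proposition~\ref{prop:crit} with $\delta=\delta_1/2$, and set $\nu=1/\epsilon$. Let $p>p_c$. Since $\pi_p\ge\theta(p)$, the hypothesis of the proposition holds for $N=\max(N_0,\theta(p)^{-1/\epsilon})$. By \eqref{eq:mf}, $N\le CL_p$. Lemma~\ref{lem:static} now gives Theorem~\ref{thm:unique}, the statement on slabs, and \eqref{eq:diam} and \eqref{eq:vol} without the factor $R^{-c}$.

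To obtain this factor, let $p\ge p_c$, let $R$ be large, and put $N=R^{1/(2d)}$. The events in \eqref{eq:diam} and \eqref{eq:vol} both imply $0\lr\partial B_N$. If $\pi_p(N)<N^{-\epsilon}$, their probabilities are therefore at most $N^{-\epsilon}$. Otherwise Lemma~\ref{lem:static} applies with some $\ell\le N$, and their probabilities are at most $C\exp(-cR^{1/3})$. In both cases they are at most $CR^{-c}$. Taking the geometric mean of the two bounds finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(a) Suppose that $\pi_{p_c}(N)\ge N^{-\epsilon}$ for some $N\ge N_0$. Then at $p_c$ the origin is $\ell$-good with probability at least $1-\delta_1/2$, for some $\ell$. This event is local, so its probability is continuous in $p$. Lemma~\ref{lem:static} then gives percolation at some $p<p_c$, which is absurd. Hence $\pi_{p_c}(R)\le CR^{-\epsilon}$, and $\theta$ vanishes on $[0,p_c]$.

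Let $p_c\le p<p'$. The expected number of cells meeting $B_R$ is at most $CR^d$. The standard coupling of the colours and \eqref{eq:diam} give
\[\theta(p')-\theta(p)\le\big(\pi_{p'}(R)-\pi_p(R)\big)+\big(\pi_p(R)-\theta(p)\big)\le C(p'-p)R^d+CR^{-c}.\]
Optimizing over $R$ gives H\"older continuity.

(b) Cover $B_R$ by unit balls and use the FKG inequality. This gives $\P_{p_c}[B_R\lr\partial B_{3R}]\le CR^d\pi_{p_c}(R)$. For large $R$ the left-hand side is at least a constant $c(d)>0$. Indeed, otherwise the local event $\{B_R\lr\partial B_{3R}\}\cup\cH(B_{3R},R)^c$ would have small probability at some $p>p_c$, and a Peierls argument would exclude percolation at $p$. Together with (a), we obtain for $p>p_c$ and large $R$
\[\P_p[R\le\Diam(\cC_0)<\infty]\ge\pi_p(R)-\theta(p)\ge cR^{-d}-C(p-p_c)^c.\]
Take $R=(p-p_c)^{-\nu'}$ with $\nu'>0$ small. As $p\downarrow p_c$, the right-hand side is at least $cR^{-d}/2$. This contradicts \eqref{eq:diam} if $\nu<\nu'$.
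\end{proof}

\section{Connecting deterministic paths}\label{sec:paths}

We now prove Proposition~\ref{prop:paths}. On $\cH(D,n)$ the set $Z$ does not depend on the points outside $B_{20n}$. By \eqref{eq:empty}, it is enough to prove that $\P_p[|\gamma\cap Z|<k]\le2\ep/3$ for every spanning $\gamma$.

Write $\pi=\pi_p$. We will choose a large integer $J$, then a small $\delta>0$, and then $a\in(0,\frac14]$ such that $(50J)^a\le1+\delta$. Set $r=n/(10J)$ and assume that $n$ is large and $a$-regular. By \eqref{eq:reg},
\begin{equation}\label{eq:flat}
\pi(r)\le(1+\delta)\pi(5n)\qquad\text{and}\qquad\pi(t)\le2(r/t)^{1/4}\pi(5n)\quad\text{for }1\le t\le r.
\end{equation}
Let $m=m(d)$ be such that the unit sphere can be covered by $m$ caps of chordal radius $1/5$. The first step is to find local events which make a connection to $T$ very likely.

\begin{lemma}\label{lem:seed}
For each $z$ with $3n\le|z|\le4n$ there is an event $Y_z\subset\{z\lr\partial B_r(z)\}$, depending only on the points in $B_{2r}(z)$, such that
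\[\P_p[Y_z]\ge\frac{\pi(5n)}{2m}\qquad\text{and}\qquad\P_p[z\notin Z\mid Y_z]\le\delta^{1/(2m)}.\]
\end{lemma}
\begin{proof}
Let $\rho=|z-y|\in[2n,5n]$, so that $B_\rho(z)\subset D$. The cap $S_1$ of $\partial B_\rho(z)$ with centre $y$ and chordal radius $\rho/5$ lies in $T$. Cover this sphere by rotated copies $S_1,\dots,S_m$ of $S_1$. Let $\Phi$ and $\Phi_i$ be the conditional probabilities, given the points in $B_{2r}(z)$, of the events $\{z\lr\partial B_\rho(z)\}$ and $\{z\lr S_i\text{ in }B_\rho(z)\}$. By the FKG inequality,
\[\prod_{i=1}^m(1-\Phi_i)\le1-\Phi.\]

Let $I=\cH(B_r(z),r)\cap\{z\lr\partial B_r(z)\}$. This event depends only on the points in $B_{2r}(z)$. By \eqref{eq:empty} and the first inequality in \eqref{eq:reg}, we have $\E_p[\1_I\Phi]\ge(1-\delta)\pi(\rho)$ for large $n$. By \eqref{eq:flat}, $\P_p[I]\le(1+\delta)\pi(\rho)$. Hence $\E_p[\1_I(1-\Phi)]\le2\delta\pi(\rho)$. For small $\delta$, Markov's inequality gives
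\[\P_p[I,\ 1-\Phi\le\sqrt\delta]\ge\pi(\rho)/2.\]
On this event, $1-\Phi_i\le\delta^{1/(2m)}$ for some $i$. By rotation invariance, $Y_z=I\cap\{1-\Phi_1\le\delta^{1/(2m)}\}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:paths}]
Let $q=\lfloor r/(3\sqrt d)\rfloor$. For $0\le i<J$ and $0\le j<q$, choose $z_{i,j}\in\gamma$ whose norm is within $\sqrt d$ of $3n+(10i+1)r+3\sqrt d\,j$. Set
\[N_i=\sum_j\1_{Y_{z_{i,j}}}.\]
Points with different values of $i$ are more than $4r$ apart, so the $N_i$ are independent. By Lemma~\ref{lem:seed}, $\E_p[N_i]\ge q\pi(5n)/(2m)$.

Let $t=|j-j'|/4\ge1$. Then $t\le r$ and $|z_{i,j}-z_{i,j'}|\ge4t$. The event $Y_z$ implies $z\lr\partial B_t(z)$. Using \eqref{eq:empty} to decouple the two arms, and then \eqref{eq:flat}, we get
\[\P_p[Y_{z_{i,j}}\cap Y_{z_{i,j'}}]\le\pi(t)^2+Ce^{-ct^d}\le4(r/t)^{1/2}\pi(5n)^2+Ce^{-ct^d}.\]
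Summing over $j$ and $j'$ gives
\[\E_p[N_i^2]\le Cq^2\pi(5n)^2+Cq\le Cq^2\pi(5n)^2,\]
because $q\pi(5n)^2\ge q(5n)^{-1/2}\ge1$ for large $n$. By the Paley--Zygmund inequality, $\P_p[N_i\ge\E_p[N_i]/2]\ge c_2$, where $c_2>0$ depends only on $d$. Choose $J$ so that a binomial variable with parameters $J$ and $c_2$ is smaller than $k$ with probability at most $\ep/3$.

Let $N_i'$ be the number of $j$ such that $Y_{z_{i,j}}$ occurs but $z_{i,j}\notin Z$. By Lemma~\ref{lem:seed} and Markov's inequality,
\[\P_p\big[N_i'\ge\E_p[N_i]/2\text{ for some }i\big]\le2J\delta^{1/(2m)},\]
which is at most $\ep/3$ for small $\delta$. Thus, with probability at least $1-2\ep/3$, we have $N_i>N_i'$ for at least $k$ values of $i$. Each such $i$ provides a different point of $\gamma\cap Z$.
\end{proof}

\end{document}
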